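\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\Db}{\overline{\mathcal D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Diagonals]{Diagonals of arbitrary operators in $II_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A diagonal of an operator $T$ in a $II_1$ factor is the conditional expectation of a unitary conjugate of $T$ onto a fixed maximal abelian subalgebra. The known versions of the Schur-Horn theorem in this setting concern self-adjoint or normal operators.

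We treat arbitrary operators. We prove that a limit of diagonals of $T$ becomes a true diagonal when it is moved, however slightly, toward the trace of $T$. We show that the diagonals of all operators are described by Schur-type inequalities, up to boundary points, if and only if the factor has property $\Gamma$. For such a factor, the diagonals of finite matrices determine the ultrapowers into which it embeds. In the hyperfinite factor the Schur-Horn problem for non-normal matrices is undecidable, and the constants in the inequalities are not computable.
\end{abstract}
\maketitle

\section{Introduction}

Let $\M$ be a $II_1$ factor with normalized trace $\tau$, let $\A\subseteq\M$ be a maximal abelian self-adjoint subalgebra (a MASA), and let $E:\M\to\A$ be the trace-preserving conditional expectation. No separability is assumed. The set of {\em diagonals} of $T\in\M$ is
$$
\D(T)=\{E(UTU^*): U\in\M \text{ unitary}\}.
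$$
The members of its norm closure $\Db(T)$ will be called {\em approximate diagonals}. Arveson and Kadison \cite{AK} sought a Schur-Horn theorem for self-adjoint operators in this setting, and they stressed how much can be lost when diagonals are replaced by their limits. We take up their problem with no hypothesis on $T$, and reach three conclusions.

First, the loss occurs only at the boundary. If $B\in\Db(T)$ and $0\le\theta<1$, then $\theta B+(1-\theta)\tau(T)$ is a diagonal of $T$ itself (Theorem \ref{exact}). This holds for every operator and every MASA in every $II_1$ factor.

Second, every approximate diagonal $B$ satisfies the inequalities
\begin{equation}\label{schur}
\re\tau(CB)\le w_C(T):=\sup_U\re\tau(CUTU^*),\qquad C\in\A,
\end{equation}
which for self-adjoint $T$ amount to those of Schur. The converse, which is the counterpart of Horn's theorem, holds for all $T\in\M$ precisely when $\M$ has property $\Gamma$ of Murray and von Neumann. This is also the exact condition for all unitary orbits in $\M$ to have convex weak$^*$ closure (Theorem \ref{gamma}).

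Third, the answer depends on the factor even when $T$ is a finite matrix. For a factor with property $\Gamma$, having the same approximate diagonals of matrices as the hyperfinite factor $\R$ is equivalent to Connes embeddability (Theorem \ref{embed}). In $\R$ the inequalities (\ref{schur}) characterize approximate diagonals, but no algorithm can evaluate their right sides (Theorem \ref{undec}). This last assertion relies on the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of \cite{JNVWY}.

We decide which boundary points of $\Db(T)$ are diagonals only for self-adjoint $T$. Proposition \ref{code} shows that in general this question contains the problem of solving an arbitrary finite system of orthogonality relations among projections.

\section{Earlier results}\label{S:earlier}

The theorem of Schur \cite{Sc} and Horn \cite{Ho} identifies the diagonals of a self-adjoint matrix as the sequences majorized by its eigenvalues. For self-adjoint $B,T\in\M$ with decreasing eigenvalue functions $\beta,\lambda$ on $(0,1)$, one writes $B\prec T$ if $\int_0^s\beta\le\int_0^s\lambda$ for all $s$, with equality for $s=1$. It was shown in \cite{AK} that $E(T)\prec T$, and it was asked there whether every $B\in\A$ with $B\prec T$ is the expectation of an operator in the norm-closed unitary orbit of $T$. We will use the following approximate answer from \cite{AM}.

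\begin{thm}[Argerami-Massey]\label{AMthm}
If $T$ is self-adjoint, then the $\sigma$-strong closure of $\D(T)$ is the set of self-adjoint $B\in\A$ with $B\prec T$.
\end{thm}

After partial results in \cite{DFHS} and \cite{BR}, the question was answered affirmatively by Ravichandran \cite{Ra}. Approximate theorems for normal operators and commuting tuples are due to Kennedy and Skoufranis \cite{KS1} and to Massey and Ravichandran \cite{MR}. The latter paper has an exact theorem when both spectra are finite, and it shows by example that the exact statement can fail for commuting tuples. Theorem \ref{exact} confines all such failures to the boundary. The version of Thompson's theorem in \cite{KS2} allows arbitrary $T$, but it concerns the two-sided orbit $\{UTV\}$ and so involves only $|T|$. For type $I$ factors we refer to \cite{AK}, \cite{KW} and \cite{BJ} on compact self-adjoint operators, and to \cite{MT} on diagonals that lie in the interior of the essential numerical range of an arbitrary operator.

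Constant diagonals of arbitrary operators are provided by the following result \cite[Theorem 3.1]{WFY}, which is our starting point. A {\em partition} will mean a finite family of mutually orthogonal projections with sum $1$; zero terms are ignored.

\begin{thm}[Wen-Fang-Yao]\label{WFYthm}
Given $X_1,\dots,X_n\in\M$, there is a partition $(p_j)$ in $\M$ such that $p_jX_lp_j=\tau(X_l)p_j$ for all $j$ and $l$.
\end{thm}

It is convenient to identify $T$ with the pair $(\re T,\im T)$ and to allow any number of entries. By a {\em tuple} we mean a list $X=(X_1,\dots,X_n)$ of self-adjoint operators, not necessarily commuting. The maps $E$ and $\tau$, and multiplication by operators, act entrywise, and $\D(X)$, $\Db(X)$ are defined as before. For $\xi\in\mathbb R^n$ we put $\xi\cdot X=\sum\xi_jX_j$, and
$$
\|X\|=\sup_{|\xi|=1}\|\xi\cdot X\|,\qquad \|X\|_2^2=\sum_j\tau(X_j^2).
$$
Both norms are unitarily invariant, and $E$ is contractive for both. A tuple in $\A$ can be regarded as an $\mathbb R^n$-valued function on a nonatomic probability space, and then $\|X\|$ is the essential supremum of its length $|X|$.

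\begin{prop}\label{average}
Let $X$ be an $n$-tuple in $\M$.
\begin{enumerate}
\item[(i)] For every nonzero projection $e\in\A$ there is a unitary $U$ with $U(1-e)=1-e$, hence $\|U-1\|_2\le2\tau(e)^{1/2}$, such that
$$
E(UXU^*)=(1-e)E(X)+\frac{\tau(eX)}{\tau(e)}\,e .
$$
\item[(ii)] Let $(e_\alpha)$ be a partition in $\A$ and let $b_\alpha\in\mathbb R^n$. Then $\sum b_\alpha e_\alpha\in\D(X)$ iff there is a partition $(p_\alpha)$ in $\M$ with $\tau(p_\alpha)=\tau(e_\alpha)$ and $\tau(p_\alpha X)=\tau(e_\alpha)b_\alpha$. In particular, $\D(X)$ is invariant under averaging over any partition in $\A$.
\item[(iii)] $\Db(X)$ is the weak$^*$ closure of $\D(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): Theorem \ref{WFYthm}, applied in $e\M e$, gives $e=\sum p_j$ with $p_jXp_j=bp_j$, where $b=\tau(eX)/\tau(e)$. Write $e=\sum f_j$ with projections $f_j\in\A$ of trace $\tau(p_j)$, and choose a unitary $W\in e\M e$ with $Wp_jW^*=f_j$. Then $U=W+1-e$ satisfies $f_jUXU^*f_j=bf_j$, and the formula follows.

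(ii): If $E(UXU^*)$ has averages $b_\alpha$ on the $e_\alpha$, then $p_\alpha=U^*e_\alpha U$ is such a partition. Conversely, conjugate the $p_\alpha$ onto the $e_\alpha$ and apply (i) to each $e_\alpha$ in turn.

(iii): Averaging over a partition is continuous from the weak$^*$ topology to the norm topology. So if $B$ is in the weak$^*$ closure of $\D(X)$, all its averages lie in $\Db(X)$ by (ii); and $B$ is a norm limit of its averages.
\end{proof}

Sections \ref{S:exact} and \ref{S:sa} deal with the passage from $\Db(T)$ to $\D(T)$. Sections \ref{S:code}--\ref{S:matrix} deal with the shape of $\Db(T)$.

\part{Exact diagonals}

\section{Diagonals and approximate diagonals}\label{S:exact}

\begin{thm}\label{exact}
Let $X$ be any operator, or any tuple, in $\M$. Then
\begin{equation}\label{shrink}
\theta B+(1-\theta)\tau(X)\in\D(X),\qquad B\in\Db(X),\quad 0\le\theta<1.
\end{equation}
If $1,X_1,\dots,X_n$ are linearly independent, then the elements (\ref{shrink}) make up exactly the norm interior of $\Db(X)$, relative to the affine space of tuples in $\A$ having trace $\tau(X)$.
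\end{thm}

The difficulty is that the unitaries which produce better and better approximations to a given diagonal need not converge. We will deduce Theorem \ref{exact} from the next result, according to which a small error can be corrected by a unitary close to $1$, at the cost of a slight contraction. Call a tuple {\em orthonormal} if $\tau(X)=0$ and $\|\xi\cdot X\|_2=|\xi|$ for all $\xi$.

\begin{thm}\label{step}
Given integers $n\ge1$, $N\ge2$ and a number $K>0$, there is a $\rho>0$ with the following property. Let $X$ be an orthonormal $n$-tuple in $\M$ with $\|X\|\le K$, and let $B$ be a tuple in $\A$ such that
$$
\tau(B)=0,\qquad \|B-(1-1/N)E(X)\|<\rho .
$$
Then for every $\delta>0$ there is a unitary $U\in\M$ with
$$
\|U-1\|_2\le 6/\sqrt N,\qquad \|E(UXU^*)-B\|\le3\delta .
$$
\end{thm}

The correction will be manufactured in a corner of trace $1/N$ and then distributed over the whole algebra. This takes three lemmas. The first says that a nondegenerate tuple has all small step functions of trace zero among its diagonals.

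\begin{lem}\label{ball}
Given $n$ and $K\ge\sigma>0$, there is a $\kappa>0$ with the following property. Let $X$ be an $n$-tuple in a $II_1$ factor with $\tau(X)=0$, $\|X\|\le K$, and $\|\xi\cdot X\|_2\ge\sigma|\xi|$ for all $\xi$. If $(e_\alpha)$ is a partition in the MASA, $|c_\alpha|\le\kappa$ and $\sum\tau(e_\alpha)c_\alpha=0$, then $\sum c_\alpha e_\alpha\in\D(X)$.
\end{lem}

\begin{proof}
Put $a=\sigma^2/(4K)$ and $s=a/(nK)$, so that $ns\le1/4$. If $|\xi|=1$ and $y=\xi\cdot X$, then $\tau(y_+)=\tau(|y|)/2\ge\tau(y^2)/(2K)\ge2a$. Hence the spectral projection of $y$ for $[a,\infty)$ has trace at least $a/K=ns$.

We choose mutually orthogonal projections $p_1,\dots,p_n$ of trace $s$ inductively, writing $v_j=\tau(p_jX)/s$. At the $j$th stage take a unit vector $\xi_j$ orthogonal to $v_1,\dots,v_{j-1}$. The infimum of $1-p_1-\cdots-p_{j-1}$ and the spectral projection of $\xi_j\cdot X$ for $[a,\infty)$ has trace at least $s$, and we take $p_j$ under it. Then $\xi_j\cdot v_j\ge a$ and $|v_j|\le K$. It follows that $|\det(v_1,\dots,v_n)|\ge a^n$, and by Cramer's rule
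$$
c=\sum_{j=1}^n\gamma_j(c)v_j,\qquad |\gamma_j(c)|\le K^{n-1}a^{-n}|c|,\qquad c\in\mathbb R^n,
$$
with linear functionals $\gamma_j$. Put $p_0=1-p_1-\cdots-p_n$, $\ell_0=-\gamma_1-\cdots-\gamma_n$, and $\ell_j=\ell_0+\gamma_j/s$ for $j\ge1$. Since $\tau(X)=0$,
\begin{equation}\label{bary}
\sum_{j=0}^n(1+\ell_j(c))\tau(p_j)=1,\qquad \sum_{j=0}^n(1+\ell_j(c))\tau(p_jX)=c .
\end{equation}
There is a $\kappa>0$, depending only on $n,K,\sigma$, such that $|c|\le\kappa$ implies $|\ell_j(c)|\le1$ for all $j$.

The numbers $t_{\alpha j}=\tau(e_\alpha)(1+\ell_j(c_\alpha))$ are nonnegative, and $\sum_\alpha t_{\alpha j}=1$. By Theorem \ref{WFYthm}, $p_j$ is a finite sum of projections on each of which $X$ compresses to a scalar tuple. Cutting each of these in the proportions $t_{\alpha j}$, we obtain projections $p_{\alpha j}$ with
$$
\sum_\alpha p_{\alpha j}=p_j,\qquad \tau(p_{\alpha j})=t_{\alpha j}\tau(p_j),\qquad\tau(p_{\alpha j}X)=t_{\alpha j}\tau(p_jX).
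$$
By (\ref{bary}), the projections $\sum_jp_{\alpha j}$ satisfy the condition of Proposition \ref{average}(ii).
\end{proof}

The second lemma finds a small corner in which $X$ remains nondegenerate.

\begin{lem}\label{corner}
Given $n$ and $L\ge2n$, there is a $\sigma\in(0,1]$ with the following property. If $X$ is an orthonormal $n$-tuple and $g_1,\dots,g_L$ is a partition, then some sum $r$ of $2n$ of the $g_l$ satisfies $\|r(\xi\cdot X)r\|_2\ge\sigma|\xi|$ for all $\xi$.
\end{lem}

\begin{proof}
Consider the compact set of all families of $L^2$ positive semidefinite quadratic forms on $\mathbb R^n$ whose sum is $|\xi|^2$. Each family has a subfamily of at most $n$ forms whose sum is positive definite, because forms can be selected one at a time so as to reduce the common kernel. Thus the least eigenvalue of the sum, maximized over subfamilies of at most $n$ forms, is a positive continuous function on this set. Let $\sigma^2$ be its minimum.

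Apply this to the forms $\|g_l(\xi\cdot X)g_{l'}\|_2^2$. The selected pairs $(l,l')$ involve at most $2n$ indices. Any sum $r$ of $2n$ of the $g_l$ that includes these indices will do.
\end{proof}

The third lemma distributes the correction. The unitary can be kept close to $1$ because a single reflection of $\mathbb R^N$ carries a coordinate vector to a vector whose coordinates are all equal.

\begin{lem}\label{spread}
Let $N\ge2$, let $r\in\A$ be a projection of trace $1/N$, and let $X$ be an $n$-tuple with $\|E(X)-cr-b(1-r)\|\le\delta$, where $b,c\in\mathbb R^n$ and $\delta>0$. Put $d=c/N+(1-1/N)b$. Then there is a unitary $U$ with
$$
\|U-1\|_2\le4/\sqrt N,\qquad\|E(UXU^*)-d\|\le2\delta .
$$
\end{lem}

\begin{proof}
Put $Y=X-E(X)$ and $\eta=\delta/\sqrt N$. As $\mathcal F$ runs over the partitions in $\A$, the maps $y\mapsto\sum_{f\in\mathcal F}fyf$ form a decreasing net of projections on $L^2(\M)$, whose limit is $E$ because $\A$ is maximal abelian. So there is an $\mathcal F$ refining $\{r,1-r\}$ with $\sum_{\mathcal F}\|fYf\|_2^2<\eta^2/4$.

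For a large integer $m$, cut each member of $\mathcal F$ into projections of $\A$ of trace $1/(Nm)$ and a remainder of smaller trace. The sum of the remainders under $r$ can again be cut into projections of trace $1/(Nm)$, and the same is true under $1-r$. The total trace of the remainders tends to $0$ as $m\to\infty$. For large $m$ we therefore have a partition $f_{l,j}$ in $\A$, indexed by $1\le l\le N$ and $j\in\mathbb Z/m$, into projections of equal trace, such that
$$
r=\sum_jf_{1,j},\qquad\sum_{l,j}\|f_{l,j}Yf_{l,j}\|_2^2<\eta^2/2,\qquad\|Y\|_2^2/m<\eta^2/2 .
$$
The average of $\sum_j\sum_{l\ne l'}\|f_{l,j+s_l}Yf_{l',j+s_{l'}}\|_2^2$ over all $(s_1,\dots,s_N)\in(\mathbb Z/m)^N$ is at most $\|Y\|_2^2/m$. After shifting the labels in each row, we may thus assume that the projections $g_j=\sum_lf_{l,j}$ satisfy
\begin{equation}\label{cells}
\Big\|\sum_jg_jYg_j\Big\|_2<\eta .
\end{equation}

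For each $j$ choose matrix units $w^j_{ll'}\in\M$ with $w^j_{ll}=f_{l,j}$. Let $H$ be the hyperplane reflection of $\mathbb R^N$ that carries $(1,0,\dots,0)$ to $N^{-1/2}(1,\dots,1)$, and put $W=\sum_{j,l,l'}H_{ll'}w^j_{ll'}$. Then $W$ is unitary, and $(1-W)/2$ is a projection of trace $1/N$, so $\|W-1\|_2=2/\sqrt N$. Since $f_{l,j}WrW^*f_{l,j}=H_{l1}^2f_{l,j}$, we have $E(WrW^*)=1/N$. Since $W$ commutes with the projections $g_j\in\A$, (\ref{cells}) shows that $Y'=E(WYW^*)$ satisfies $\|Y'\|_2<\eta$. Consequently
$$
E(WXW^*)=d+\Delta+Y',\qquad\|\Delta\|\le\delta .
$$

The set where $|Y'|>\delta$ has measure at most $\eta^2/\delta^2=1/N$. Enlarge it to a projection $e\in\A$ of trace $1/N$. Then $|\tau(eY')|/\tau(e)\le\sqrt N\|Y'\|_2\le\delta$. So $E(WXW^*)$ is within $2\delta$ of $d$ on $1-e$, and so is its average on $e$. Apply Proposition \ref{average}(i) to $e$ and $WXW^*$ to obtain a unitary $W'$ with $\|W'-1\|_2\le2/\sqrt N$, and take $U=W'W$.
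\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
We may assume $K\ge1$. Let $L=2nN$, take $\sigma$ from Lemma \ref{corner} and then $\kappa$ from Lemma \ref{ball}, and put $\rho=\kappa/N$.

Given $X$, $B$ and $\delta$, choose a partition $(e_\alpha)$ in $\A$ such that, on $e_\alpha$, the functions $E(X)$ and $B$ are within $\delta$ of their respective averages $b_\alpha$ and $d_\alpha$. The vectors $c_\alpha=Nd_\alpha-(N-1)b_\alpha$ satisfy
$$
|c_\alpha|\le\kappa,\qquad\sum\tau(e_\alpha)c_\alpha=0 .
$$
By Lyapunov's convexity theorem for nonatomic vector measures, there is a partition $g_1,\dots,g_L$ in $\A$ with $\tau(g_le_\alpha)=\tau(e_\alpha)/L$ and $\tau(g_lX)=0$ for all $l,\alpha$. Let $r$ be given by Lemma \ref{corner}. Then $\tau(re_\alpha)=\tau(e_\alpha)/N$ and $\tau(rX)=0$. Normalizing the trace of $r\M r$ only increases $2$-norms, so Lemma \ref{ball} applies to the tuple $rXr$, the MASA $\A r$ and the partition $(re_\alpha)$. It yields a unitary $U_1\in\M$ with $U_1(1-r)=1-r$, hence $\|U_1-1\|_2\le2/\sqrt N$, such that $X'=U_1XU_1^*$ satisfies
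$$
E(X')=(1-r)E(X)+\sum c_\alpha re_\alpha .
$$

Now apply Lemma \ref{spread} in each factor $e_\alpha\M e_\alpha$, to the tuple $e_\alpha X'e_\alpha$, the projection $re_\alpha$ and the vectors $b_\alpha,c_\alpha$. The sum $U_2$ of the resulting unitaries satisfies $\|U_2-1\|_2\le4/\sqrt N$ and $\|E(U_2X'U_2^*)-\sum d_\alpha e_\alpha\|\le2\delta$. Thus $U=U_2U_1$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
There is nothing to prove if $X$ is scalar. Otherwise, $X$ is the image under an injective affine map of an orthonormal basis for the real span of the operators $X_j-\tau(X_j)$. So we may assume that $X$ is orthonormal. Let $\rho_N$ be given by Theorem \ref{step} for $K=\|X\|$; it serves for all unitary conjugates of $X$.

Let $B\in\Db(X)$. Theorem \ref{step} shows that $\Db(X)$ contains all trace zero tuples of $\A$ at distance less than $\rho_N$ from $(1-1/N)B$. The numbers $(1-1/N)^m$ are dense in $[0,1]$, so $\Db(X)$ is invariant under multiplication by $[0,1]$. If $\theta<1$ and $N$ is large, then $\theta B\in(1-1/N)\Db(X)$, and hence $\theta B$ is an interior point. Conversely, if $B'$ is an interior point, then $B'/\theta\in\Db(X)$ for some $\theta<1$. This proves the second assertion.

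To prove (\ref{shrink}), choose integers $N_j\ge2$ such that
$$
\sum_{j\ge1}N_j^{-1/2}<\infty,\qquad\Pi:=\prod_{j\ge1}(1-1/N_j)>\theta .
$$
Put $B_0=(\theta/\Pi)B\in\Db(X)$ and $B_j=(1-1/N_j)B_{j-1}$, so that $B_j\to\theta B$. There is a unitary $U_0$ satisfying the case $j=0$ of
\begin{equation}\label{induct}
\|E(U_jXU_j^*)-B_j\|<\min(\rho_{N_{j+1}},2^{-j}).
\end{equation}
Given $U_{j-1}$ satisfying (\ref{induct}), Theorem \ref{step} applies to $U_{j-1}XU_{j-1}^*$, $B_j$ and $N_j$. It provides a unitary $U_j$ satisfying (\ref{induct}) and $\|U_j-U_{j-1}\|_2\le6N_j^{-1/2}$. The unitary group of $\M$ is complete in the $2$-norm, so the $U_j$ converge to a unitary $U$, and $E(UXU^*)=\theta B$.
\end{proof}

\section{Self-adjoint operators}\label{S:sa}

For self-adjoint operators, Theorem \ref{exact} also disposes of the boundary. We include the argument because it gives a short solution of the problem posed in \cite{AK}. The central case of Theorem \ref{sa}, in which $\Phi>0$ on $(0,1)$, is due to Ravichandran \cite[Theorem 5.8]{Ra}, who also constructs his unitary as a limit of small corrections.

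Let $T\in\M$ and $B\in\A$ be self-adjoint, with eigenvalue functions $\lambda$ and $\beta$. There are projection-valued measures $P$ in $\M$ and $Q$ in $\A$, defined on $(0,1)$ and having Lebesgue measure as their trace, such that $T=\int\lambda\,dP$ and $B=\int\beta\,dQ$ \cite[Proposition 2.3]{AM}. Put
$$
\Phi(s)=\int_0^s(\lambda-\beta),\qquad
\Omega=\{s:\Phi(s)=0,\ \lambda(s)\text{ is not an eigenvalue of }T\}.
$$

\begin{thm}\label{sa}
$B\in\D(T)$ iff $B\prec T$ and there is a partial isometry $V\in\M$ with $V^*V=P(\Omega)$, $VV^*=Q(\Omega)$ and $VT=BV$.
\end{thm}

\begin{proof}
Note that $\lambda-\beta=\Phi'=0$ almost everywhere on $\{\Phi=0\}$.

For necessity we may assume $B=E(T)$, so that $B\prec T$. Let $s\in\Omega$ and write $x=\lambda(s)$, $P_s=P((0,s))$, $Q_s=Q((0,s))$. Then $P_s$ is the support of $(T-x)_+$, and
$$
0=\tau\big((P_s-Q_s)(T-x)\big)=\tau\big((1-Q_s)(T-x)_+\big)+\tau\big(Q_s(T-x)_-\big).
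$$
Hence $Q_s\ge P_s$, and so $Q_s=P_s$. Thus $P$ and $Q$ agree on the $\sigma$-algebra generated by the null sets and the intervals $(0,s)$, $s\in\Omega$. This contains $(0,s)$ for $s\in\overline\Omega$, hence the intervals complementary to $\overline\Omega$, hence all Borel subsets of $\overline\Omega$. We can therefore take $V=P(\Omega)$.

For sufficiency, we divide $(0,1)$ into countably many Borel sets $S$ for which there are partial isometries $V_S$ from $P(S)$ to $Q(S)$ with $E(V_STV_S^*)=BQ(S)$. Then $U=\sum V_S$ is unitary and $E(UTU^*)=B$. One of the sets is $\Omega$. The rest of $\{\Phi=0\}$ splits into countably many sets on which $\lambda$ and $\beta$ are almost everywhere the same constant, and there any $V_S$ will do.

It remains to divide $\{\Phi>0\}$. Since $\Phi$ is Lipschitz, almost every $a>0$ has the property that $\Phi'$ exists and is nonzero at all points of $\Phi^{-1}(a)$. Choose such numbers $a_1>a_2>\cdots\to0$, and let $a_0=\infty$. The sets
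$$
S=\{s\in I:\Phi(s)\le a_{m-1}\},\qquad m\ge1,\quad I\text{ a component of }\{\Phi>a_m\},
$$
are disjoint, have positive measure and cover $\{\Phi>0\}$. Fix one of them. By the choice of $a_m$ there is a $c>0$ such that
$$
\int_{S\cap(0,s)}(\lambda-\beta)=\min(\Phi(s),a_{m-1})-a_m\ge c\operatorname{dist}(s,\partial I),\qquad s\in\overline I .
$$
The integral vanishes at the right endpoint of $I$, so $\lambda$ and $\beta$ have the same mean $\mu$ on $S$. We also have $|\int_{S\cap(0,s)}(\beta-\mu)|\le2\|B\|\operatorname{dist}(s,\partial I)$. Hence, for small $\epsilon>0$, the decreasing function $\beta+\epsilon(\beta-\mu)$ on $S$ is majorized by $\lambda|_S$.

Let $W$ be any partial isometry from $P(S)$ to $Q(S)$. By Theorem \ref{AMthm} and Proposition \ref{average}(iii), $(B+\epsilon(B-\mu))Q(S)$ is an approximate diagonal of $WTW^*$ in $Q(S)\M Q(S)$. Theorem \ref{exact}, with $\theta=1/(1+\epsilon)$, shows that $BQ(S)$ is a diagonal, and this provides $V_S$.
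\end{proof}

If $B\prec T$, then $T'=\int\lambda\,dQ$ satisfies the conditions of Theorem \ref{sa} with $V=Q(\Omega)$, and $T'$ belongs to the norm-closed unitary orbit of $T$ by \cite[Theorem 5.4]{AK}. This recovers Ravichandran's answer to the question of Arveson and Kadison. Theorem \ref{sa} also shows that $\theta=1$ cannot be allowed in Theorem \ref{exact}: as in the example in \cite[Section 5]{AK}, let $B$ and $T$ be equidistributed generators of nonconjugate MASAs.

\part{The Schur inequalities}

For self-adjoint $T$, the set $\Db(T)$ is convex and is computed from the spectral distribution of $T$. To see what becomes of these facts in general, we first show that a single operator can encode any finite system of orthogonality relations.

\section{Orthogonality relations}\label{S:code}

We write $\N^\omega$ for the tracial ultrapower of a $II_1$ factor $\N$ along a free ultrafilter on $\mathbb N$. Any ultrapower of $\N$ is a $II_1$ factor, and its unitaries, systems of matrix units and partitions lift to objects of the same kind in $\N$, with the traces of the projections preserved.

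\begin{defn}
A {\em system} of size $k\ge2$ over $\N$ consists of coefficients $Z_{jl}=Z_{lj}^*\in\N$, for distinct $j,l\in\{1,\dots,k\}$, and weights $t_1,\dots,t_k\in[0,1]$, not all equal to $1$. A {\em solution} is a list of projections $q_1,\dots,q_k$ such that
$$
\tau(q_j)=t_j,\qquad q_jZ_{jl}q_l=0\quad(j\ne l).
$$
\end{defn}

For $1\le j,l\le k$ put
$$
z_j=\frac{k+1+ij}{k+1-ij},\qquad z_{jl}=\frac{2z_jz_l}{z_j+z_l}.
$$
The $z_j$ are distinct points of the unit circle in the first quadrant, and $z_{jl}$ is the point where the tangents at $z_j$ and $z_l$ meet. Thus
\begin{equation}\label{tangent}
\re(\bar z_jz_{jl})=\re(\bar z_lz_{jl})=1,\qquad|z_{jl}|\le\sqrt2 .
\end{equation}
Let $d=\min_{j\ne l}(1-\re\bar z_jz_l)\in(0,1)$ and $\epsilon=d/(8k)$.

Multiplying the coefficients of a system by positive numbers does not change its solutions, so we assume that $\|Z_{jl}\|\le\epsilon$. Let $Y_1,\dots,Y_k\in\N$ be self-adjoint, of norm at most $\epsilon$. Define $G$ and $S$ in $\M=M_k(\N)$ by
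$$
G_{jj}=1,\quad G_{jl}=Z_{jl};\qquad S_{jj}=z_j(1+iY_j),\quad S_{jl}=z_{jl}Z_{jl}\qquad(j\ne l).
$$
Since $\|G-1\|\le1/8$, we can write $G=V^*V$ with $V\in\M$ invertible. Let $e_0,\dots,e_k$ be a partition in a MASA $\A\subseteq\M$ with $\tau(e_j)=t_j/k$ for $j\ge1$; then $e_0\ne0$. Put
\begin{equation}\label{TCB}
T=(V^{-1})^*SV^{-1},\qquad C=\sum_{j=1}^k\bar z_je_j,\qquad B=z_0e_0+\sum_{j=1}^kz_je_j,
\end{equation}
where $z_0$ is determined by $\tau(B)=\tau(T)$. For any $C,T\in\M$, we write $W_C(T)$ for the closure of $\{\tau(CUTU^*):U\in\M\text{ unitary}\}$.

\begin{prop}\label{code}
Let $T,C,B$ be as in (\ref{TCB}), and let $t=(t_1+\cdots+t_k)/k$.
\begin{enumerate}
\item[(i)] The points of $W_C(T)$ with real part $t$ are exactly the numbers
$$
t+\frac ik\sum_j\tau(q_jY_j),\qquad(q_j)\text{ a solution in }\N^\omega .
$$
\item[(ii)] Suppose that all $Y_j=0$. Then $B\in\D(T)$ iff the system has a solution in $\N$, and $B\in\Db(T)$ iff it has a solution in $\N^\omega$.
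\end{enumerate}
\end{prop}

\begin{proof}
Fix $m\in\{1,\dots,k\}$. The operator $L=G-\re(\bar z_mS)$ has entries
$$
L_{jj}=1-\re(\bar z_mz_j)+\im(\bar z_mz_j)Y_j,\qquad L_{jl}=(1-\re(\bar z_mz_{jl}))Z_{jl}.
$$
By (\ref{tangent}) its $m$th row and column vanish. Its other diagonal entries are at least $d-\epsilon$, and its off-diagonal part has norm at most $3(k-1)\epsilon$. So $L\ge0$, and its null projection is the $m$th diagonal matrix unit $f_m$ of $M_k(\N)$. Now $V_m=Vf_m$ is a partial isometry with initial projection $f_m$, because $G_{mm}=1$. It follows that
\begin{equation}\label{support}
1-\re(\bar z_mT)=(V^{-1})^*LV^{-1}
\end{equation}
is positive, with null projection $V_mV_m^*$.

Let $p_1,\dots,p_k$ be projections in $\M$ with $\tau(p_j)=t_j/k$. By (\ref{support}),
\begin{equation}\label{face}
\re\big(\bar z_j\tau(p_jT)\big)\le t_j/k,
\end{equation}
with equality iff $p_j\le V_jV_j^*$. The latter means that $p_j=V_jq_jV_j^*$ for a projection $q_j\in\N\cong f_j\M f_j$ of normalized trace $t_j$. The only possibly nonzero entry of $V_j^*V_l$ is $G_{jl}$, and that of $V_j^*TV_j$ is $S_{jj}$. So when equality holds for all $j$, the $p_j$ are mutually orthogonal iff $(q_j)$ is a solution, and
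\begin{equation}\label{value}
\bar z_j\tau(p_jT)=\big(t_j+i\tau(q_jY_j)\big)/k .
\end{equation}
The mutually orthogonal families with the given traces are exactly the families $p_j=U^*e_jU$ with $U$ unitary. All of this is equally valid in $\M^\omega=M_k(\N^\omega)$.

Since $W_C(T)$ is the set of numbers $\tau(CUTU^*)=\sum_j\bar z_j\tau(p_jT)$ with $U$ unitary in $\M^\omega$, (i) follows from (\ref{face}) and (\ref{value}).

If all $Y_j=0$, we have shown that there is a solution in $\N$ (resp.\ $\N^\omega$) iff there is a unitary $U$ in $\M$ (resp.\ $\M^\omega$) with $\tau(e_jUTU^*)=z_j\tau(e_j)$ for $j\ge1$. The same equation for $j=0$ is then automatic. Thus solvability in $\N$ says that $B$ is the average of a diagonal over $(e_j)$, and solvability in $\N^\omega$ says that $B$ is a limit of such averages. Now (ii) follows from Proposition \ref{average}(ii).
\end{proof}

\section{Horn's theorem and property $\Gamma$}\label{S:gamma}

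A $II_1$ factor has property $\Gamma$ if each of its finite subsets commutes, to any accuracy in the $2$-norm, with a unitary of trace zero. By a theorem of Dixmier \cite{Di}, there is then for every $k$ a net of projections $e_\nu$ of trace $1/k$ which is {\em central}, in the sense that $\|e_\nu x-xe_\nu\|_2\to0$ for all $x$. The hyperfinite factor has property $\Gamma$, and the free group factors do not.

\begin{thm}\label{gamma}
For a $II_1$ factor $\M$ with MASA $\A$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\M$ has property $\Gamma$.
\item[(ii)] The unitary orbit of every $T\in\M$ has convex weak$^*$ closure.
\item[(iii)] $\Db(T)$ is convex for every $T\in\M$.
\item[(iv)] If $T\in\M$ and $B\in\A$ satisfy the Schur inequalities (\ref{schur}), then $\theta B+(1-\theta)\tau(T)$ is a diagonal of $T$ for every $\theta\in[0,1)$.
\item[(v)] $W_C(T)$ is convex for every $T\in\M$ and every normal $C\in\M$ with finite spectrum.
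\end{enumerate}
\end{thm}

The convexity in (ii) holds in every $II_1$ factor when $T$ is self-adjoint, by a result of Akemann and Sherman, and Sherman proved it for operators satisfying a divisibility condition; see \cite[Section 4]{Sh}. Dykema and Skoufranis \cite{DS} showed that $W_C(T)$ is convex in every $II_1$ factor when $C$ is self-adjoint, as Westwick \cite{We} had done for matrices.

We need to know that property $\Gamma$ can be tested on a bounded number of operators. That discovery is due to Shen and Shi \cite[Theorem 3.1]{SS}, who show that one operator suffices. We prove the weaker variant that we use.

\begin{lem}\label{six}
Let $\N$ be a $II_1$ factor in which any six self-adjoint operators commute with some projection of trace $1/2$ in $\N^\omega$. Then $\N$ has property $\Gamma$.
\end{lem}

\begin{proof}
It suffices to show that if the hypothesis holds for $m\ge6$ operators, then it holds for $m+1$. By working with representing sequences term by term, one sees that it holds for any $m$ self-adjoint operators of $\N^\omega$. Given self-adjoint $x_1,\dots,x_{m+1}\in\N$, we can write $\N^\omega$ as a $2\times2$ matrix algebra over a factor so that $x_1,\dots,x_m$ are diagonal. Store their $2m$ self-adjoint entries, four at a time, in $\lceil m/2\rceil$ self-adjoint matrices
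$$
\begin{pmatrix}y_1&y_3+iy_4\\y_3-iy_4&y_2\end{pmatrix}.
$$
Together with $x_{m+1}$ and two self-adjoint generators of $M_2(\mathbb C)$, these make $\lceil m/2\rceil+3\le m$ operators, and the algebra they generate contains $x_1,\dots,x_{m+1}$. Some projection of trace $1/2$ commutes with all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
(i)$\implies$(ii): Let $e_\nu$ be a central net of projections of trace $1/2$. Its weak$^*$ cluster points lie in the center of $\M$, so $e_\nu\to1/2$ weak$^*$. Given unitaries $U$ and $V$, the operators $w_\nu=e_\nu U+(1-e_\nu)V$ satisfy $\|w_\nu w_\nu^*-1\|_2\to0$. By polar decomposition there are unitaries $W_\nu$ with $\|W_\nu-w_\nu\|_2\to0$. Then
$$
\|W_\nu TW_\nu^*-e_\nu UTU^*-(1-e_\nu)VTV^*\|_2\to0,
$$
so $W_\nu TW_\nu^*\to(UTU^*+VTV^*)/2$ weak$^*$. The closure of the orbit is therefore midpoint convex, and hence convex.

(ii)$\implies$(iii): By compactness and Proposition \ref{average}(iii), $E$ maps the weak$^*$ closure of the orbit onto $\Db(T)$.

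(iii)$\implies$(iv): The set $\Db(T)$ is convex and weak$^*$ compact, and $\A$ is dense in its predual $L^1(\A)$. So (\ref{schur}) implies $B\in\Db(T)$ by the Hahn-Banach theorem, and Theorem \ref{exact} applies.

(iv)$\implies$(v): By (iv), $\Db(T)$ is the convex set defined by (\ref{schur}). After a unitary conjugation we may assume $C\in\A$. Then $W_C(T)$ is the closure of the image of $\Db(T)$ under $B\mapsto\tau(CB)$.

(v)$\implies$(i): Write $\M=M_{10}(\N)$ and $\N=M_2(\N_0)$. It is enough to verify the hypothesis of Lemma \ref{six} for $\N_0$, since property $\Gamma$ passes from $\N_0$ to matrix algebras over it. Let $x_1,\dots,x_6\in\N_0$ be self-adjoint, and regard $x_l$ as $\operatorname{diag}(x_l,x_l)\in\N$. Put $x_0=1$ and $x_7=f=\operatorname{diag}(1,0)$. Consider the system over $\N$ with ten unknowns $q_a,q_b,q_0,\dots,q_7$, all of weight $1/2$, and relations
$$
q_aq_l=0,\qquad q_bx_lq_l=0,\qquad 0\le l\le7 .
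$$
The first relations say that $q_l=1-q_a$ for all $l$. The second for $l=0$ then says that $q_b=q_a$, and the others say that $q_a$ commutes with $x_1,\dots,x_7$. So the solutions in $\N^\omega$ correspond to the projections $q_a=\operatorname{diag}(q',q'')$ such that $q',q''\in\N_0^\omega$ commute with $x_1,\dots,x_6$ and $\tau(q')+\tau(q'')=1$.

Form $T$ and $C$ as in (\ref{TCB}), with $Y_a=\epsilon f$ and the other $Y_j$ zero. By Proposition \ref{code}(i), $W_C(T)$ meets the line $\re z=1/2$ exactly in the points $1/2+i\epsilon\tau(q')/20$. Both $q'=0$ and $q'=1$ occur. Since $W_C(T)$ is convex, some solution has $\tau(q')=1/2$, as required.
\end{proof}

\section{Diagonals of matrices}\label{S:matrix}

Let $T,B\in M_n(\mathbb C)$, with $B=\operatorname{diag}(b_1,\dots,b_n)$. Embed $M_n(\mathbb C)$ unitally in $\M$ so that the diagonal matrices lie in $\A$. By Proposition \ref{average}(ii), $B\in\D(T)$ iff there is a partition $(p_j)$ in $\M$ with
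\begin{equation}\label{mat}
\tau(p_j)=1/n,\qquad n\,\tau(p_jT)=b_j,\qquad j=1,\dots,n .
\end{equation}
Similarly, $B\in\Db(T)$ iff the second set of equations can be satisfied to any accuracy. All unital embeddings of $M_n(\mathbb C)$ in $\M$ are unitarily conjugate, so these conditions depend only on $T$, $B$ and $\M$. We say that $B$ is a diagonal, or an approximate diagonal, of $T$ {\em in $\M$}. For self-adjoint $T$, Theorem \ref{sa} shows that both conditions reduce to the classical Schur inequalities, whatever the factor.

\begin{rem}\label{finite}
Suppose that a system has rational weights and coefficients in $M_r(\mathbb C)$. Take $Y_j=0$ and $V\in M_{kr}(\mathbb C)$ in (\ref{TCB}). After tensoring $T$ with an identity matrix of suitable size, we can take $T$ and $B$ to be matrices, with $B$ diagonal. These matrices do not depend on $\N$, and Proposition \ref{code}(ii) applies to them in every factor $M_k(\N)$.

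If the original coefficients $Z_{jl}$ are all $0$ or $1$, then such matrices $T,B$ can be computed with entries in $\mathbb Q(i)$. For this we construct a rational upper triangular $V$ with unit columns $v_l$, starting from the first coordinate vector. Given $v_1,\dots,v_{l-1}$, which form a basis of $\mathbb Q^{l-1}$, let $x\in\mathbb Q^{l-1}$ satisfy $x\cdot v_j=Z_{jl}$ for $j<l$. Choose a rational $h>0$ with $2h\le\epsilon$ and $h|x|<1$, and put
$$
v_l=\frac{(2hx,\,1-h^2|x|^2)}{1+h^2|x|^2}\in\mathbb Q^l .
$$
The off-diagonal entries of $V^*V$ are then positive multiples of the $Z_{jl}$, and they do not exceed $\epsilon$.
\end{rem}

\begin{thm}\label{embed}
Let $\M$ and $\M_1$ be $II_1$ factors, and assume that $\M$ has property $\Gamma$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\M$ embeds unitally in some ultrapower of $\M_1$.
\item[(ii)] Whenever a diagonal matrix $B$ is an approximate diagonal of a matrix $T$ in $\M$, it is an approximate diagonal of $T$ in $\M_1$.
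\end{enumerate}
In particular, $\M$ embeds in an ultrapower of $\R$ iff matrices have the same approximate diagonals in $\M$ as in $\R$.
\end{thm}

Connes' embedding problem has been linked with Horn's problem with matrix coefficients by Collins and Dykema \cite{CD}, and with optimal couplings of tuples of matrices in \cite{GJNS}. In the proof below, the passage from orthogonality of projections to a Jordan homomorphism goes back to Dye \cite{Dy}, and the use of Jordan homomorphisms in embedding problems to Kirchberg \cite{Ki}.

\begin{proof}
(i)$\implies$(ii): Lift the matrix units of $M_n(\mathbb C)$, and a partition that nearly satisfies (\ref{mat}), from the ultrapower to $\M_1$.

(ii)$\implies$(i): Fix a unital copy of $M_2(\mathbb C)$ in each factor that occurs. For a system with coefficients in $M_2(\mathbb C)$, solvability does not depend on the copy chosen. Solvability in any ultrapower of $\N$ implies that the relations can be satisfied in $\N$ to any accuracy in the $2$-norm, by projections of the prescribed traces; and this is equivalent to solvability in $\N^\omega$.

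We claim that if such a system has rational weights and is solvable in $\M$, then it is solvable in $\M_1^\omega$. Let $k$ be its size, and write $\M=M_k(\N)$, $\M_1=M_k(\N_1)$. Let $e_\nu$ be a central net of projections of trace $1/k$ in $\M$, and identify each $e_\nu\M e_\nu$ with $\N$. Then $x\mapsto(e_\nu xe_\nu)$ is a unital $*$-homomorphism of $\M$ into an ultrapower of $\N$, and it preserves the trace because $\M$ has only one tracial state. So the system is solvable in $\N^\omega$. By Remark \ref{finite} and hypothesis (ii), it is solvable in $\N_1^\omega$, which is a unital subfactor of $\M_1^\omega$. This proves the claim.

Choose rank one projections $f_1,f_2,f_3\in M_2(\mathbb C)$ which, with $1$, span $M_2(\mathbb C)$. Let $F$ be a finite set of nonzero projections of $\M$ containing $1,f_1,f_2,f_3$. Consider the system with unknowns $q_p$, $p\in F$, with rational weights $t_p\ge0$ satisfying $\tau(p)-1/|F|\le t_p\le\tau(p)$, and with relations
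$$
q_pq_{p'}=0\ \text{ if }pp'=0,\qquad q_1(1-f_j)q_{f_j}=0\ \text{ for }j=1,2,3 .
$$
It is solved in $\M$ by any projections $q_p\le p$ of the right traces. By the claim, there are projections $q_p^F\in\M_1$ of trace $t_p$ that satisfy the relations to within $1/|F|$ in the $2$-norm. Take a cofinal ultrafilter on the directed set of all $F$. In the corresponding ultrapower of $\M_1$, put $\phi(p)=(q_p^F)_F$ and $\phi(0)=0$.

The map $\phi$ sends projections to projections and preserves traces and orthogonality. Hence $\phi(1)=1$, and the second set of relations gives $\phi(f_j)=f_j$. If $pp'=0$, then $\phi(p)+\phi(p')$ and $\phi(p+p')$ are both the complement of $\phi(1-p-p')$, so $\phi$ is finitely additive. The Mackey-Gleason theorem \cite{BW} states that a bounded finitely additive Banach space valued measure on the projections of a von Neumann algebra with no type $I_2$ summand extends to a bounded linear map. The extension of $\phi$ satisfies $\phi(x)=\phi(x)^*$ and $\phi(x^2)=\phi(x)^2$ for self-adjoint $x$ of finite spectrum, hence for all self-adjoint $x$. So it is a Jordan $*$-homomorphism.

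By \cite[Theorem 3.3]{St}, there is a central projection $z$ in the von Neumann algebra generated by $\phi(\M)$ such that $z\phi$ is multiplicative and $(1-z)\phi$ is antimultiplicative. But $\phi$ is the identity on $M_2(\mathbb C)$, so $(1-z)(xy-yx)=0$ for all $x,y\in M_2(\mathbb C)$. Some such commutator is invertible, and therefore $z=1$. Thus $\phi$ is a unital trace-preserving embedding.

The last assertion follows because $\R$ embeds in every $II_1$ factor.
\end{proof}

\begin{cor}
There are a matrix $T$ and a diagonal matrix $B$ such that $B$ is a diagonal of $T$ in some $II_1$ factor, but is not even an approximate diagonal of $T$ in $\R$.
\end{cor}

\begin{proof}
By \cite{JNVWY}, some $II_1$ factor $\M_0$ with separable predual embeds in no ultrapower of $\R$. Theorem \ref{embed}, applied to $\M=\M_0\bar\otimes\R$, gives matrices $T,B'$ such that $B'$ is an approximate diagonal of $T$ in $\M$ but not in $\R$. By Theorem \ref{exact}, we can take $B=\theta B'+(1-\theta)\tau(T)$ with $\theta<1$ close to $1$.
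\end{proof}

We turn finally to $\R$ itself. If $T$ and $C$ are $n\times n$ matrices, with $C$ diagonal, then the right side of (\ref{schur}) has the elementary expression
$$
w_C(T)=\sup_{m\ge1}\ \max_{U\in U(nm)}\frac1{nm}\re\operatorname{trace}\big((C\otimes1_m)U(T\otimes1_m)U^*\big).
$$
When $T$ is self-adjoint and $C$ is a projection of rank $k$, this is the number $(\lambda_1+\cdots+\lambda_k)/n$ of the classical theorem.

\begin{thm}\label{undec}
Consider pairs $(T,B)$ of matrices over $\mathbb Q(i)$, with $B$ diagonal. The set of pairs for which $B$ is not a diagonal of $T$ in $\R$ is not recursively enumerable. The same is true with ``approximate diagonal'' in place of ``diagonal''. No algorithm computes $w_C(T)$ to a prescribed accuracy from matrices $T,C$ over $\mathbb Q(i)$ with $C$ diagonal.
\end{thm}

We use the main theorem of \cite{JNVWY} in its synchronous form; see also \cite{BCV}. A {\em game} consists of finite sets $I,O$, a probability measure $\mu$ on $I\times I$ with rational values, and a set $\Lambda\subseteq I^2\times O^2$ of losing quadruples. We may assume that $\mu(x,y)>0$ whenever $(x,y,a,b)\in\Lambda$. A {\em strategy} in a tracial von Neumann algebra is a choice of a partition $(P_{x,a})_{a\in O}$ for each $x\in I$, and its {\em loss} is
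$$
\sum_{(x,y,a,b)\in\Lambda}\mu(x,y)\,\tau(P_{x,a}P_{y,b}).
$$
The theorem provides an algorithm that converts a Turing machine into a game. If the machine halts, some finite dimensional strategy has loss $0$. If it does not, every finite dimensional strategy has loss at least $1/2$. The translation of games into orthogonality relations used below is taken from \cite{MRV}.

\begin{proof}[Proof of Theorem \ref{undec}]
Given a machine and its game, consider unknowns $q_{x,a}$, with the relation $q_{x,a}q_{y,b}=0$ whenever $(x,a)\ne(y,b)$ and either $x=y$ or $(x,y,a,b)\in\Lambda$. Call the weights $t_{x,a}\geq0$ {\em admissible} if they are multiples of $1/(10|O|)$, if $t_{x,a}=0$ when $(x,x,a,a)\in\Lambda$, and if
$$
4/5\le\sum_at_{x,a}\le9/10,\qquad x\in I .
$$
There are finitely many admissible choices of weights, and Remark \ref{finite} computes a pair $(T,B)$ for each. Recall that $\R\cong M_k(\R)$.

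If the machine halts, there is a strategy in $\R$ with loss $0$, so that $P_{x,a}P_{y,b}=0$ on $\Lambda$. Rounding $\frac9{10}\tau(P_{x,a})$ down gives admissible weights, and subprojections of the $P_{x,a}$ solve that system. So $B\in\D(T)$ for one of the pairs.

Conversely, suppose that $B\in\Db(T)$ for one of the pairs. Then its system has a solution in $\R^\omega$. The projection $r_x=1-\sum_aq_{x,a}$ has trace at most $1/5$, and by adding it to one of the $q_{x,a}$ we obtain a strategy $(P_{x,a})$ in $\R^\omega$. We always have $\tau(P_{x,a}P_{y,b})\ge\tau(q_{x,a}q_{y,b})$, and the right side vanishes on $\Lambda$. Summing the differences over all $a,b$, we find that the loss is at most
$$
\sum_{x,y}\mu(x,y)\big(1-\tau((1-r_x)(1-r_y))\big)\le2/5 .
$$
Lifting the partitions to $\R$ and approximating them in a matrix subalgebra gives a finite dimensional strategy with loss less than $1/2$. So the machine halts.

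Thus the machine runs forever iff $B\notin\D(T)$ for all of the finitely many pairs, and also iff $B\notin\Db(T)$ for all of them. Since the set of machines that run forever is not recursively enumerable, the first two assertions follow.

By Theorem \ref{gamma} and Proposition \ref{average}(ii), the diagonal $n\times n$ matrices in $\Db(T)$ form a compact convex set whose support function is $C\mapsto w_C(T)$. Hence $B\notin\Db(T)$ iff $\re\tau(CB)>w_C(T)$ for some diagonal $n\times n$ matrix $C$ over $\mathbb Q(i)$. An algorithm for $w_C(T)$ would allow these pairs to be enumerated.
\end{proof}

The matrices in Theorem \ref{undec} have unbounded size, and the proof says nothing about any one of them.

\vskip0.1in
{\bf Problem.} Is there a single matrix $T$ for which $w_C(T\otimes1)$, evaluated in $\R$, is not a computable function of the diagonal matrix $C$ of arbitrary compatible size? What is the least size of a matrix $T$ for which $\Db(T)$ depends on the ambient $II_1$ factor?
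\vskip0.1in

\end{document}
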